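# Critical percolation in high-dimensional boxes and cones: Green function asymptotics and the Kozma–Nachmias corner conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For critical percolation in high dimensions, we show that the two-point function restricted to a domain equals a constant times the Dirichlet Green function, up to a polynomially small relative error. This holds in dilates of any convex body and in Lipschitz cones. We deduce that the centre of $[-n,n]^d$ is connected inside the cube to a given corner with probability $(c+o(1))n^{2-2d}$. This proves a conjecture of Kozma and Nachmias in a sharp form. We also compute the one-arm, two-point and volume exponents of every such cone, extending the half-space theorem of Chatterjee and Hanson.

## 1. Introduction

### 1.1 Setting and previous results

We consider bond percolation at $p=p_c$ in high dimensions, in the sense of [CH]. The lattice is either nearest-neighbour $\mathbb Z^d$ with $d\ge11$, or the spread-out lattice with $d>6$ and sufficiently large range $L$. In the first case put $L=1$.

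For $D\subset\mathbb R^d$, let $\tau_D(x,y)$ be the probability that $x$ and $y$ are joined by an open path with all its vertices in $D$. Put $\tau=\tau_{\mathbb Z^d}$, $\langle x\rangle=1+|x|$, $\Lambda_r(x)=(x+[-r,r]^d)\cap\mathbb Z^d$ and $\Lambda_r=\Lambda_r(0)$. Let $\Gamma(x)=c_d|x|^{2-d}$ be the fundamental solution of $-\Delta$, and let $G_\Omega$ be the Dirichlet Green function of an open set $\Omega$.

Besides the FKG, BK and tree-graph [AN] inequalities, we use three percolation theorems. There are $\mathsf a>0$ and $\epsilon_0\in(0,1]$ such that [HHS, Ha, FH]

$$\tau(x,y)=\mathsf a\,\Gamma(x-y)\big(1+O(|x-y|^{-\epsilon_0})\big).\tag{1}$$

Kozma and Nachmias [KN] proved

$$\mathbb P(0\leftrightarrow\Lambda_n^c)\asymp n^{-2}.\tag{2}$$

For the half-space $\mathbb H=\{x_1\ge0\}$, Panis and Schapira [PS1] proved

$$\tau_{\mathbb H}(x,y)\asymp\frac{(1+\min\{x_1,|x-y|\})(1+\min\{y_1,|x-y|\})}{\langle x-y\rangle^{d}}.\tag{3}$$

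Estimate (3) completes work of Chatterjee and Hanson [CH] and of Chatterjee, Hanson and Sosoe [CHS]. The main theorem of [CH] gives, up to constants, the half-space one-arm probability $n^{-3}$, the half-space volume tail $t^{-3/4}$, and three regimes of (3). The same paper proves $\tau_{\Lambda_n}\asymp\tau$ for points at macroscopic distance from the boundary.

It is believed that $\tau_D$ behaves like the Green function of $D$. According to [PS2, §1.2], complete results were available only for $\mathbb Z^d$ and $\mathbb H$, and even the cube was open. In particular, Kozma and Nachmias [KN, p. 378] conjectured that
$$\tau_{\Lambda_n}(0,(n,\dots,n))\asymp n^{2-2d}.$$
This conjecture was a main motivation for [CH].

Scaling limits and sharp one-arm asymptotics for the unrestricted cluster were obtained recently [BH, CCHS2, CCFK]. A scaling limit alone does not give an up-to-constants estimate at a corner, because the errors must be summed over all scales between $1$ and $n$.

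### 1.2 New results

Call an open set *starlike* if it is star-shaped with respect to every point of some ball. Nonempty convex open sets are starlike, and so are wedges of any angle less than $2\pi$. Bounded starlike sets and starlike cones are Lipschitz domains. Cones have apex $0$ and are not all of $\mathbb R^d$.

**Theorem 1 (Green function asymptotics).** There is $\epsilon>0$, depending only on the lattice, with the following property. Let $\Omega_*$ be a bounded starlike set or a starlike cone. There are $C,\rho_0$ such that, for every translate $\Omega$ of a dilate of $\Omega_*$ and all $x,y\in\Omega\cap\mathbb Z^d$,

$$\left|\frac{\tau_\Omega(x,y)}{\mathsf a\,G_\Omega(x,y)}-1\right|\le C\rho^{-\epsilon}\le\frac12$$

whenever $\rho:=\min\{|x-y|,\operatorname{dist}(x,\partial\Omega),\operatorname{dist}(y,\partial\Omega)\}\ge\rho_0$.

The error does not depend on the size of $\Omega$, so the theorem applies down to a bounded distance from the boundary.

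**Theorem 2 (Cubes).** Put $d_i(x)=n+1-|x_i|$. Uniformly in $n$ and $x,y\in\Lambda_n$,

$$\tau_{\Lambda_n}(x,y)\asymp\langle x-y\rangle^{2-d}\prod_{i=1}^d\min\Big\{1,\frac{d_i(x)\,d_i(y)}{\langle x-y\rangle^2}\Big\}.$$

Moreover, $\lim_{n\to\infty}n^{2d-2}\,\tau_{\Lambda_n}(0,(n,\dots,n))$ exists and lies in $(0,\infty)$.

For a starlike cone $\mathcal K$, define $\alpha>0$ by $\alpha(\alpha+d-2)=\lambda_1$, where $\lambda_1$ is the first Dirichlet eigenvalue of $\mathcal K\cap\mathbb S^{d-1}$. Let $\mathfrak h$ be a positive harmonic function on $\mathcal K$ that is homogeneous of degree $\alpha$ and vanishes on $\partial\mathcal K$. Put $\mathcal K_n=\mathcal K\cap(-n,n)^d$. For $\Omega\in\{\mathcal K,\mathcal K_1\}$, let
$$k_\Omega(y)=\lim_{z\to0}G_\Omega(z,y)/\mathfrak h(z).$$

**Theorem 3 (Cones).** Fix $x\in\mathcal K\cap\mathbb Z^d$ whose lattice component in $\mathcal K$ contains points arbitrarily far from $\partial\mathcal K$. Let $\mathcal C_{\mathcal K}(x)$ be its open cluster in $\mathcal K$.

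(a) $\mathbb P(\mathcal C_{\mathcal K}(x)\not\subset\Lambda_n)\asymp n^{-2-\alpha}$.

(b) There is $U(x)\in(0,\infty)$ such that, if $\Omega\in\{\mathcal K,\mathcal K_1\}$ and $y_n\in\mathbb Z^d$ satisfy $y_n/n\to y\in\Omega$, then
$$\tau_{n\Omega}(x,y_n)\sim\mathsf a\,U(x)\,k_\Omega(y)\,n^{2-d-\alpha}.$$

(c) $\mathbb P(|\mathcal C_{\mathcal K}(x)|\ge t)\asymp t^{-(2+\alpha)/4}$.

The half-space has $\alpha=1$. There (a) and (c) are the results of [CH], while (b) sharpens the known bounds to $\tau_{\mathbb H}(0,y)\sim c\,y_1|y|^{-d}$ as $y\to\infty$ nontangentially. The orthant $\{x_1,\dots,x_k>0\}$ has $\alpha=k$, and a wedge of angle $\varphi$ has $\alpha=\pi/\varphi$.

The main step is a mean value property with a polynomial error, valid in an arbitrary set.

**Theorem 4 (Mean value property).** There are $C,\gamma>0$ and, for each large integer $r$, a probability measure $\mu_r$ on $\Lambda_r\setminus\Lambda_{r-L}$, invariant under the symmetries of the cube, such that the following holds. If $D\supset\Lambda_{5r}(x)$, $y\in D\setminus\Lambda_{5r}(x)$ and $f=\tau_D(\cdot,y)$, then

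$$\Big|f(x)-\sum_u\mu_r(u)f(x+u)\Big|\le Cr^{-\gamma}\max_{\Lambda_{5r}(x)}f.$$

### 1.3 Method and credits

Section 3 turns the Simon–Lieb inequality into an identity and shows that its weights are almost local. Other reversals of this inequality appear in [DP, PS2]. The use of the sparseness of a cluster near its exit points goes back to [KN].

Section 4 shows that a long connection forgets its target at a polynomial rate, using a contraction of Doeblin–Harris type. This is a quantitative relative of the incipient infinite cluster constructions in [Ke, CCHS1].

Sections 5 and 6 deduce Theorem 1 from a maximum principle. The barriers are harmonic functions corrected by Green potentials, as in the study of random walks in cones [DW]. Section 7 proves Theorems 2 and 3.

## 2. Targets and a three-point bound

Constants $c,C$ depend on the lattice and on parameters declared fixed. Scales such as $R$ are assumed large in terms of those parameters. We use the elementary bound

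$$\sum_a\langle a-t\rangle^{2-d}(k+|a-u|)^{2-d}\le C(k+|t-u|)^{4-d}\qquad(k\ge1).\tag{4}$$

A *box* $S$ is a product of integer intervals. An *exit edge* of $S$ is a lattice edge $e=(u,w)$ with $u\in S$ and $w\notin S$. The set of such $u$ is $\partial S$. For $x,t\in S$ and $u\in\partial S$,

$$\tau_S(x,t)\le C\langle t-u\rangle\langle x-t\rangle^{1-d},\qquad \tau_S(x,u)\le C\langle x-u\rangle^{1-d},\qquad\sum_{v\in\partial S}\tau_S(x,v)\le C.\tag{5}$$

These follow by applying (3) to the $2d$ half-spaces whose intersection is $S$.

A *target* is a pair $T=(\mathcal G,Y)$, where $\mathcal G$ is a set of lattice edges and $Y$ is a finite set of vertices. When working with $T$, all edges outside $\mathcal G$ are declared closed. A *source* is a pair $\sigma=(W,V)$ of disjoint finite vertex sets, and $|\sigma|=|W|+|V|$. Put

$$F(\sigma)=\mathbb P(W\leftrightarrow Y\text{ off }V),\qquad f(x)=\mathbb P(x\leftrightarrow Y),\qquad[f]_R=\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}f(x).$$

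Here "off $V$" means by a path with no vertex in $V$. We call $T$ an *$R$-target* if $Y\cap\Lambda_R=\emptyset$ and $|Y|\le R^{1/4}$. It is *full* if $\mathcal G$ contains every edge within $\Lambda_R$.

Cutting a self-avoiding open path at its first exit edge and applying BK gives the Simon–Lieb inequality

$$f(x)\le\sum_{(u,w)\text{ exit edge of }S}\mathbb P(x\leftrightarrow u\text{ in }S)\,f(w)\qquad(x\in S,\ Y\cap S=\emptyset).\tag{6}$$

**Lemma 5.** (i) If $Y\cap\Lambda_R=\emptyset$, then $\max_{\Lambda_{R/2}}f\le C[f]_R$.

(ii) For an $R$-target and $w,w'\in\Lambda_{R/4}$,
$$\mathbb P(w\leftrightarrow Y,\ w'\leftrightarrow Y)\le C\langle w-w'\rangle^{-5/2}[f]_R.$$

*Proof.* For (i), apply (5) and (6) to $S=\Lambda_j$ and average over integers $j\in[2R/3,3R/4]$.

For (ii), take a self-avoiding open path from $w$ to some $y\in Y$. Take another from $w'$ to $Y$, and stop it if it meets the first. If they do not meet, BK gives the bound $f(w)f(w')\le CR^{1/4+2-d}[f]_R$. Meeting points $t\in\Lambda_{R/2}$ contribute at most
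$$\sum_{t\in\Lambda_{R/2}}\tau(w,t)\tau(w',t)f(t)\le C\langle w-w'\rangle^{4-d}[f]_R.$$

If the paths meet outside $\Lambda_{R/2}$, cut them at their first exits from $\Lambda_j$ and $\Lambda_{j'}$ respectively. The remaining pieces connect both exit points to $y$. Apply BK and (5), and average over $j,j'\in[R/3,2R/5]$. This case contributes at most
$$CR^{-2d}\sum_{y\in Y}\mathbb EX_y^2,\qquad X_y=|\{z\in\Lambda_R:z\leftrightarrow y\}|.$$
We claim that $\mathbb EX_y^2\le CR^{17/4}\,\mathbb EX_y$. Since $\mathbb EX_y\le CR^d[f]_R$, the contribution is then at most $CR^{9/2-d}[f]_R$. This suffices because $d\ge7$.

The claim follows from a tree-splitting argument as in [Hu]. Let $m=\lceil R^{17/4}\rceil$, and let $\mathcal B$ be the event that some cluster has at least $m$ vertices in $\Lambda_R$. The tree-graph inequality and (1) give the standard bound
$$\mathbb E|\{z\in\Lambda_R:z\leftrightarrow x\}|^k\le C_kR^{4k-2}$$
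(see [Ai]). Taking $k=4d+4$, Markov's inequality and a union bound over $x\in\Lambda_R$ give $\mathbb P(\mathcal B)\le1/2$.

Let $\mathsf D$ be the degree of the lattice, and suppose $X_y\ge i+\mathsf Dm$ with $i\ge1$. Take a finite open tree rooted at $y$ that contains the counted vertices. Choose a minimal descendant subtree with at least $m$ counted vertices. It has at most $\mathsf Dm$ of them, so the rest of the tree witnesses $X_y\ge i$. By BK,
$$\mathbb P(X_y\ge i+\mathsf Dm)\le\tfrac12\mathbb P(X_y\ge i).$$
Therefore
$$\mathbb EX_y^2\le2\sum_{j\ge0}(j+1)\mathsf Dm\,2^{-j}\sum_{i=1}^{\mathsf Dm}\mathbb P(X_y\ge i)\le Cm\,\mathbb EX_y.\qquad∎$$

## 3. An exit decomposition

Fix $\kappa>0$. Let $T$ be an $R$-target and $S\subset\Lambda_{R/5}$ a box. Let $\sigma=(W,V)$ be a source in $S$ at distance at least $\kappa R$ from $\partial S$.

Let $\mathcal C$ be the set of vertices joined to $W$ by open paths in $S\setminus V$. For $u\in\partial S$, let $\mathcal C_u^\ell$ be the vertex set of the cluster of $u$ in $S\cap\Lambda_\ell(u)$.

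Write $\tau'\le\tau_S$ for the two-point function in $S$ of percolation on $\mathcal G$. Let $b$ be a number such that, for all $x\in W$ and $u\in\partial S$,

$$\tau'(x,t)\le b\langle t-u\rangle\ \text{ if }|t-u|\le\kappa R/2,\qquad\sum_{t\in S}\tau'(x,t)\tau'(t,u)\le bR^2.\tag{7}$$

By (5) we may always take $b=CR^{1-d}$. A smaller value is needed only in Section 7.

For $A\subset S$, call an exit edge $e=(u,w)$ *$A$-good* if $u\in A$, $e$ is open, and $w\leftrightarrow Y$ off $A$. Let $N_A$ be the number of $A$-good edges. With $0/0=0$, set
$$\Phi(e,A)=\mathbb E\big[\mathbf 1\{e\text{ is }A\text{-good}\}/N_A\big].$$
Note that $\Phi(e,A)\le f(w)$. We have the exact identity

$$F(\sigma)=\sum_e\mathbb E\,\Phi(e,\mathcal C\cup V).\tag{8}$$

Indeed, an open path from $W$ to $Y$ off $V$ leaves $\mathcal C$ for the last time through a $(\mathcal C\cup V)$-good edge. Conversely, any such edge gives a connection. The event $\{\mathcal C=A\}$ depends only on edges within $S$ that touch $A$, and $(A\cup V)$-goodness does not depend on these edges. This proves (8).

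For $u\in\partial S$ and $k\ge1$, define
$$I_k(A)=\sum_{a\in A}(k+|a-u|)^{2-d},\qquad J_k(A)=\sum_{a\in A\cap\partial S}(k+|a-u|)^{-5/2}.$$

**Lemma 6.** For $1\le k\le R$ and $1\le\ell\le R^{1/2}$,

$$\mathbb E\big[\mathbf 1_{u\in\mathcal C}\,(I_k+J_k)(\mathcal C\cup V)\big]\le C|\sigma|^2b\,k^{-1/2},$$

$$\mathbb E\big[\mathbf 1_{u\in\mathcal C}\,I_1\big((\mathcal C\cup V)\setminus\mathcal C_u^\ell\big)\big]\le C|\sigma|^2b\,\ell^{-1/2}.$$

*Proof.* For $t\in S$,

$$\sum_{a\in S}\tau_S(t,a)(k+|a-u|)^{2-d}+\sum_{a\in\partial S}\tau_S(t,a)(k+|a-u|)^{-5/2}\le C(k+|t-u|)^{-5/2}.\tag{9}$$

The first sum is covered by (4). In the second, the last bound of (5) handles all terms if $|t-u|\le k$, and otherwise handles those with $|a-u|\ge|t-u|/2$. The remaining terms have $\tau_S(t,a)\le C|t-u|^{1-d}$, and their weights sum to at most $C|t-u|^{d-1-5/2}$.

Splitting at $|t-u|=\kappa R/2$ and using (5) and (7), we also have, for $x\in W$,

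$$\sum_t\tau'(x,t)\tau'(t,u)(k+|t-u|)^{-5/2}\le Cb\sum_t\frac{\langle t-u\rangle^{2-d}}{(k+|t-u|)^{5/2}}+CbR^{-1/2}\le Cbk^{-1/2}.\tag{10}$$

If $u,a\in\mathcal C$, one of the following occurs in $S$, for some $x,x'\in W$ and $t\in S$:
$$\{x\leftrightarrow u\}\circ\{x'\leftrightarrow a\},\qquad\{x\leftrightarrow t\}\circ\{t\leftrightarrow u\}\circ\{t\leftrightarrow a\}.$$
By (7) and (9), the first alternative contributes at most $C|\sigma|^2bR^{-5/2}$ to either expectation. So do the vertices of $V$. Applying BK, (9) and (10) to the second alternative proves the first assertion.

For the second assertion, the terms with $|a-u|>\ell/4$ or $|t-u|>\ell/4$ are bounded in the same way, using (10) with $k=\ell$. In the remaining terms, $a\notin\mathcal C_u^\ell$ forces the path from $t$ to $u$, or the path from $t$ to $a$, to leave $\Lambda_\ell(u)$. Cutting at the first exit and using (5), such paths have probability at most $C\ell^{1-d}$ and $C\ell^{2-d}$ respectively. For each $x$, these terms sum to at most
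$$Cb\sum_{t,a\in\Lambda_\ell(u)}\langle t-u\rangle\Big(\ell^{1-d}\langle t-a\rangle^{2-d}+\langle t-u\rangle^{1-d}\ell^{2-d}\Big)\langle a-u\rangle^{2-d}\le Cb\,\ell^{6-d}.\qquad∎$$

**Lemma 7 (Localisation).** Let $\beta=1/(8d+2)$. For $1\le\ell\le R^{1/2}$,
$$\Big|F(\sigma)-\sum_{e=(u,w)}\mathbb E\big[\mathbf 1_{u\in\mathcal C}\,\Phi(e,\mathcal C_u^\ell)\big]\Big|\le C|\sigma|^2\,bR^{d-1}\,\ell^{-\beta}\,[f]_R.$$

*Proof.* We claim that for $u\in A'\subset A\subset S$ and $k\ge1$,

$$|\Phi(e,A)-\Phi(e,A')|\le C[f]_R\big(J_k(A)+k^{2d}I_1(A\setminus A')\big).\tag{11}$$

If $A\setminus A'$ has a point within distance $k$ of $u$, this follows from $\Phi\le C[f]_R$. Assume it has none. The random variables defining the two values of $\Phi$ can differ only if $w\leftrightarrow Y$ and some exit edge $e'=(u',w')$ is good for exactly one of $A,A'$. In that case $u'\in A$ and $w'\leftrightarrow Y$.

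By Lemma 5(ii), the edges with $|u'-u|>k$ contribute at most $C[f]_RJ_k(A)$.

If $|u'-u|\le k$, then $u'\in A'$, so $e'$ is $A'$-good but not $A$-good. Hence a self-avoiding open path from $w'$ to $Y$ visits some $a\in A\setminus A'$. For given $e'$ and $a$, this has probability at most
$$\tau(w',a)f(a)\le Ck^d\langle a-u\rangle^{2-d}[f]_R.$$
There are at most $Ck^d$ such edges $e'$, which proves (11).

On $\{u\in\mathcal C\}$ we have $\mathcal C_u^\ell\subset\mathcal C$. Apply (11) in (8) with $A=\mathcal C\cup V$, $A'=\mathcal C_u^\ell$ and $k=\ell^{1/(4d+1)}$. Then use Lemma 6 and sum over the $O(R^{d-1})$ exit edges. ∎

## 4. Forgetting the target

Let $\mathcal H_R$ be the set of finite nonnegative linear combinations of full $R$-targets. Extend $F$, $f$ and $\Phi$ to $\mathcal H_R$ by linearity. The law of percolation within $S$ is the same for all full targets. Thus Lemma 5(i), identity (8), and Lemma 7 with $b=CR^{1-d}$ all hold on $\mathcal H_R$.

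**Lemma 8 (Minorisation).** There is $M\ge20$ such that for each $\theta>0$ there are $k,c>0$ with the following property. Let $R$ be large, $r=R/M$, $x\in\Lambda_r$, and let $Z\subset\Lambda_{2r}$ satisfy $|Z|\ge\theta r^d$.

Then there are a box $S\subset\Lambda_{R/5}$, a set $E$ of exit edges within distance $k$ of $Z$, and families $\mathcal A_e$ of subsets of $S$, closed under taking subsets, such that:

(i) $S\supset\Lambda_{j-k}(x)$ for some $j\ge\max\{cr,\operatorname{dist}_\infty(x,Z)\}$.

(ii) The cluster $\mathcal C$ of $x$ in $S$ satisfies $\sum_{e=(u,w)\in E}\mathbb P(u\in\mathcal C,\ \mathcal C\in\mathcal A_e)\ge c$.

(iii) If $T\in\mathcal H_R$ has $[f]_R\le s$ and $f\ge\theta s$ on $Z$, then $\Phi(e,A)\ge cs$ whenever $e=(u,w)\in E$ and $u\in A\in\mathcal A_e$.

*Proof.* The faces of the cubes $\Lambda_j(x)$ with $j\le3r$ cover $Z$. One face contains at least $c\theta r^{d-1}$ points of $Z$, which forces $j\ge c(\theta)r$. By symmetry, assume this face lies in $\{z_1=x_1+j\}$. For an integer $k$ to be chosen, put
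$$H=\{t:t_1\le x_1+j-k\},\qquad S=H\cap\Lambda_{R/5}.$$
Let $E$ consist of the edges $(u,u+\mathbf e_1)$ with $u=z-k\mathbf e_1$, where $z$ ranges over the points of $Z$ in that face. Then (i) holds.

By (3), $\tau_H(x,u)\ge c_0r^{1-d}$, where $c_0$ depends only on the lattice. Cutting at the first exit from $\Lambda_{R/5}$ and using (3) and (5) gives $\tau_H(x,u)-\tau_S(x,u)\le CR^{1-d}$. We can therefore fix $M$, independently of $\theta$, so that $\tau_S(x,u)\ge c_0r^{1-d}/2$.

Lemma 6 applies with $\kappa$ depending only on $\theta$. By Markov's inequality there is $C_1=C_1(\theta)$, independent of $k$, such that (ii) holds for
$$\mathcal A_e=\{A\subset S:\ I_k(A)\le C_1k^{-1/2},\ J_1(A)\le C_1\}.$$

Consider a single full target and a set $A$ with $u\in A\subset S$. The edge $e$ is $A$-good if the straight segment from $u$ to $z$ is open and $z\leftrightarrow Y$ off $A$. By FKG and BK,
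$$\mathbb P(e\text{ is }A\text{-good})\ge p^k\Big(f(z)-\sum_{a\in A}\tau(z,a)f(a)\Big)\ge p^k\big(f(z)-C[f]_RI_k(A)\big).$$
Lemma 5(ii) gives $\mathbb E[N_A;\,e\text{ is }A\text{-good}]\le C[f]_RJ_1(A)$. Since $1/N\ge2\lambda-\lambda^2N$ for $\lambda,N>0$,
$$\Phi(e,A)\ge2\lambda p^k\big(f(z)-C[f]_RI_k(A)\big)-C\lambda^2[f]_RJ_1(A).$$
This inequality is linear in the target, so it holds on $\mathcal H_R$. Choose $k$ with $CC_1k^{-1/2}\le\theta/2$, and then choose $\lambda$ small. This proves (iii). ∎

Lemma 8 implies a weak Harnack inequality. For $T\in\mathcal H_R$ and $r=R/M$,

$$[f]_R\le s\ \text{ and }\ \max_{\Lambda_r}f\ge\theta s\quad\Longrightarrow\quad\min_{\Lambda_r}f\ge c_*(\theta)s,\qquad c_*(\theta)>0.\tag{12}$$

Indeed, Lemma 5(i) gives $[f]_{2r}\ge c\theta s$, and also $f\le Cs$ on $\Lambda_{2r}$. So for some $\theta'>0$ depending only on $\theta$, we have $f\ge\theta's$ on a set $Z\subset\Lambda_{2r}$ of at least $\theta'r^d$ points. Now apply Lemma 8 and (8) at each $x\in\Lambda_r$.

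For distant $y$, let $T_y$ be the target (all edges, $\{y\}$) multiplied by $1/\tau(0,y)$.

**Proposition 9.** The limit $q(\sigma)=\lim_{y\to\infty}F_{T_y}(\sigma)$ exists and is invariant under translations. There is $\epsilon_1\in(0,1]$ such that, for every full $R$-target with $|Y|=1$ and every source $\sigma$ in $\Lambda_{R^{1/3}}$,
$$|F(\sigma)-q(\sigma)f(0)|\le C|\sigma|^2R^{-\epsilon_1}[f]_R.$$

*Proof.* Call the initial scale $R_0$ and fix $\ell=R_0^{1/(10d)}$. All targets below have $|Y|\le(2\ell+1)^d\le R_0^{1/8}$, so the size restriction holds at every scale $R\ge R_0^{1/2}$.

A *pair at scale $R$* consists of $T,T'\in\mathcal H_R$ and numbers $m,s$ with
$$f(0)=f'(0)=m,\qquad[f]_R\le s,\qquad[f']_R\le s.$$
Lemma 5(i) gives $m\le Cs$. Put $r=R/M$. We construct a pair at scale $\tilde R=r/4$ such that, for sources in $\Lambda_{\tilde R}$,

$$|(F-F')(\sigma)-(\tilde F-\tilde F')(\sigma)|\le C|\sigma|^2\ell^{-\beta}s.\tag{13}$$

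Moreover, for constants $c_2,C_2>0$, the new pair will satisfy

$$\text{either}\quad\tilde m=m,\ \tilde s=s/2,\qquad\text{or}\quad\tilde m\le m-c_2s,\ \tilde s=C_2s.\tag{14}$$

*Case 1: $m<c_*(1/2)s$.* By (12), $f,f'\le s/2$ on $\Lambda_r$. Keep $T,T'$ and take $\tilde s=s/2$.

*Case 2: $m\ge c_*(1/2)s$.* By (12), $f,f'\ge cs$ on $\Lambda_r$. Apply Lemma 8 with $x=0$ and $Z=\Lambda_r\setminus\Lambda_{r/2}$. The resulting box $S$ contains $\Lambda_{r/3}$.

Let $e=(u,w)$ be any exit edge of $S$, and let $A$ be a possible value of $\mathcal C_u^\ell$. The event $\{\mathcal C_u^\ell=A\}$ depends only on the edges within $S\cap\Lambda_\ell(u)$ that touch $A$. Let $\mathcal G_{u,A}$ be the set of all other edges within $S$. On this event, for a source in $\Lambda_{\tilde R}$, we have $u\in\mathcal C$ exactly when $W\leftrightarrow A$ off $V$ in $\mathcal G_{u,A}$. Consequently
$$T_{e,A}:=\mathbb P(\mathcal C_u^\ell=A)\cdot(\mathcal G_{u,A},A)\in\mathcal H_{\tilde R}$$
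satisfies
$$F_{e,A}(\sigma)=\mathbb P(u\in\mathcal C,\ \mathcal C_u^\ell=A).$$

Let $\Phi,\Phi'$ be the weights of $T,T'$, and define
$$\tilde T=\sum_{e,A}(\Phi-\Phi')_+(e,A)\,T_{e,A},\qquad\tilde T'=\sum_{e,A}(\Phi'-\Phi)_+(e,A)\,T_{e,A}.$$
Lemma 7 gives (13), and it gives $\tilde f,\tilde f'\le Cs$ on $\Lambda_{\tilde R}$. It also shows that both $\tilde f(0)$ and $\tilde f'(0)$ equal
$$m-\sum_{e,A}\min\{\Phi,\Phi'\}(e,A)\,f_{e,A}(0)+O(\ell^{-\beta}s).$$
The sum is at least $cs$ by Lemma 8(ii) and (iii), because $u\in\mathcal C\in\mathcal A_e$ implies $\mathcal C_u^\ell\in\mathcal A_e$.

Finally, make the two values at $0$ equal by adding $O(\ell^{-\beta}s)$ times a distant $T_y$ to one of $\tilde T,\tilde T'$. By (1), the function $f$ of $T_y$ is at most $2$ on $\Lambda_{R_0}$ when $y$ is far enough. So (13) is preserved, and the second alternative in (14) holds.

*Iteration.* The quantity $\Psi=m+c_2s/(2C_2)$ is comparable to $s$. In either case of (14) it decreases by at least $cs$. After $i$ steps we therefore have $s_i\le C(1-c)^is_0$.

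We can make at least $c\log R_0$ steps while staying above scale $R_0^{1/2}$. For a source in $\Lambda_{R_0^{1/3}}$, both final values of $F$ are at most $C|\sigma|s_i$, by Lemma 5(i) and a union bound. Summing (13), we find that the initial pair satisfies
$$|F(\sigma)-F'(\sigma)|\le C|\sigma|^2R_0^{-\epsilon_1}s_0.$$

Applying this to $(T_y,T_{y'})$ shows that $q$ exists. Translation invariance follows from (1). Applying it to $(T,f(0)T_y)$ and letting $y\to\infty$ proves the stated bound. ∎

We now apply the proposition to the weights $\Phi$. Let $e=(u,w)$ be an exit edge of $S$, and let $u\in A\subset S\cap\Lambda_\ell(u)$. Order the exit edges starting in $A$ uniformly at random. Then $\Phi(e,A)$ is the probability that $e$ is the first $A$-good edge.

Let $W$ be the set of outer endpoints of the open edges preceding $e$. Paths off $A$ use none of the ordered edges. So, when these edges belong to $\mathcal G$,
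$$\Phi(e,A)=p\,\mathbb E\big[F(W\cup\{w\},A)-F(W,A)\big].$$
It follows that $\phi(e,A)=\lim_{y\to\infty}\Phi_{T_y}(e,A)\in[0,1]$ exists. It depends only on $(S,e,A)$ and is invariant under lattice symmetries.

Suppose that $|Y|=1$, that $Y\cap\Lambda_{R'}(u)=\emptyset$, that $\mathcal G$ contains all edges within $\Lambda_{R'}(u)$, and that $\ell+L\le(R')^{1/3}$. Proposition 9, centred at $u$, gives

$$|\Phi(e,A)-\phi(e,A)f(u)|\le C\ell^{2d}(R')^{-\epsilon_1}\max_{\Lambda_{R'}(u)}f.\tag{15}$$

**Proof of Theorem 4.** Assume $x=0$. Let $\mathcal G$ be the set of edges within $D$, and let $Y=\{y\}$. Take $S=\Lambda_r$, $R=5r$, $R'=r$ and $\ell=r^{\epsilon_1/(4d)}$. Lemma 7, (15) and the last bound of (5) give the required inequality for the nonnegative symmetric measure
$$\mu_r'(u)=\sum_{e=(u,w)}\mathbb E\big[\mathbf 1_{u\in\mathcal C}\,\phi(e,\mathcal C_u^\ell)\big].$$
This measure does not depend on $D$ or $y$. Take $D=\mathbb Z^d$, divide by $\tau(0,y)$ and let $y\to\infty$. By (1), the total mass of $\mu'_r$ is $1+O(r^{-\gamma})$. Normalising it gives $\mu_r$. ∎

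## 5. The boundary is absorbing

**Lemma 10.** For each $\kappa\in(0,1)$ there is $M_1$ such that the following holds for all large $K$. Let $x\in D\subset\mathbb Z^d$. Suppose that, for every $r\in[K,M_1K]$, the set $\Lambda_r(x)\setminus D$ contains a cube $\Lambda_{\kappa r}(z)$. Then, for $y\in D\setminus\Lambda_{M_1K}(x)$,
$$\tau_D(x,y)\le\tfrac12\max_{\Lambda_{M_1K}(x)}\tau_D(\cdot,y).$$

*Proof.* Assume $x=0$, put $N=M_1K/2$, and fix $v\in\partial\Lambda_N$. By (5), $\tau_{\Lambda_N}(\cdot,v)\le s:=CN^{1-d}$ on $\Lambda_{N/2}$. By (6), it suffices to prove $\tau_{\Lambda_N\cap D}(0,v)\le\theta s$ for a small lattice constant $\theta$. Define
$$R_i=\frac N2\Big(\frac\kappa{4M}\Big)^i,\qquad r_i=R_i/M,\qquad D_i=\Lambda_N\cap(D\cup\Lambda_{R_i}),\qquad f_i=\tau_{D_i}(\cdot,v).$$
Each $f_i$ comes from a full $R_i$-target, and $[f_i]_{R_i}\le s$. The values $f_i(0)$ decrease with $i$ and are all at least $\tau_{\Lambda_N\cap D}(0,v)$.

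Suppose $r_i\ge K$ and $f_i(0)\ge\theta s$. By (12), $f_i\ge cs$ on $\Lambda_{r_i}$. Choose a cube $\Lambda_{\kappa r_i}(z)\subset\Lambda_{r_i}\setminus D$. It does not contain $0$, so $Q=\Lambda_{\kappa r_i/2}(z)$ is disjoint from $D_{i+1}$.

Apply Lemma 8 with $Z=\Lambda_{\kappa r_i/4}(z)$. For percolation in $D_i$, the probability that some edge of $E$ is $\mathcal C$-good is at least
$$\sum_{e\in E}\mathbb E\,\Phi(e,\mathcal C)\ge c_3s,$$
where $c_3>0$ depends only on $\kappa$ and the lattice.

By Lemmas 5(ii) and 6, the probability that some edge of $E$ and some exit edge starting outside $Q$ are both $\mathcal C$-good is at most
$$Cs\sum_{e\in E}\mathbb E\big[\mathbf 1_{u\in\mathcal C}J_{\kappa r_i/8}(\mathcal C)\big]\le Cs\,r_i^{-1/2}\le c_3s/2.$$

So with probability at least $c_3s/2$, a good edge exists and all good edges start in $Q$. On this event $0\leftrightarrow v$ in $D_i$, and every connecting path meets $Q$. Hence $f_{i+1}(0)\le f_i(0)-c_3s/2$.

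This can happen at most $2/c_3$ times. Choose $M_1$ so that $r_i\ge K$ for all $i\le2/c_3+1$. Then $f_i(0)<\theta s$ for some $i$, as required. ∎

## 6. Proof of Theorem 1

It suffices to treat bounded domains. The result for a cone follows by applying it to the dilates $\mathcal K_n$ and letting $n\to\infty$. Constants may now depend on $\Omega_*$.

### 6.1 Potential theory

Choose Euclidean coordinates, not necessarily centred at a lattice point, so that $\Omega\subset B(0,n)$ is star-shaped with respect to every point of $B(0,\kappa n)$. Here $\kappa\in(0,1)$ depends only on $\Omega_*$. Write $G=G_\Omega$ and $\delta(z)=\operatorname{dist}(z,\partial\Omega)$.

The 3G inequality for bounded Lipschitz domains [CFZ] states that

$$G(x,z)G(z,y)\le C\,G(x,y)\big(|x-z|^{2-d}+|z-y|^{2-d}\big).\tag{16}$$

Its constant is invariant under dilations.

For $0\le s\le n/2$, put $\Theta_sz=(1-s/n)z$ and $\Omega^s=\Theta_s^{-1}\Omega$. Star-shapedness gives $\Theta_s\Omega+B(0,\kappa s)\subset\Omega$. Hence, for $z\in\Omega$,

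$$|\Theta_sz-z|\le s,\qquad\delta(\Theta_sz)\ge\delta(z)/2,\qquad B(z,\kappa s)\subset\Omega^s.\tag{17}$$

For $v\in\partial\Omega$, the ball $\Theta_s^{-1}B(v,\kappa s)$ lies in $B(v,4s)\setminus\Omega$. We call this the *exterior ball property*. Let $B_t$ be Brownian motion with generator $\Delta$, and let $\zeta$ be its exit time from $\Omega$. The exterior ball property implies

$$\mathbf P_z\big(\zeta\le t^2,\ B_{[0,\zeta]}\subset B(z,5t)\big)\ge c\qquad\text{if }\delta(z)\le2t\le2n.\tag{18}$$

We also have

$$G(z,y)\le G_{\Omega^s}(z,y)\le e^{Cs/t}G(z,y)\qquad\text{if }\delta(z),\delta(y)\ge t.\tag{19}$$

To prove this, note that $G_{\Omega^s}(z,y)=(1-s/n)^{d-2}G(\Theta_sz,\Theta_sy)$. It is enough to bound the logarithmic derivative of the last factor in $s$ by $C/t$. If the two arguments are at least $t/8$ apart, this is the gradient estimate for positive harmonic functions. Otherwise write $G=\Gamma-H$. The function $H$ is positive and harmonic in each variable, and $H\le\Gamma/2$ at these arguments. The derivatives of the two terms are $O(\Gamma/n)$ and $O(H/t)$, which gives the bound.

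Fix $y\in\Omega$, and put $h=G(\cdot,y)$ and $\xi(z)=\min\{\delta(z),|z-y|\}$.

**Lemma 11.** For all $t>0$ and $x\in\Omega$,
$$\int_{\{t\le\xi\le2t\}}G(x,z)h(z)\,dz\le Ct^2h(x).$$

*Proof.* The part of the integral in $B(y,100t/\kappa)$ is bounded by (16). The rest lies in the compact set
$$\Sigma=\{z\in\Omega:\ t\le\delta(z)\le2t,\ |z-y|\ge100t/\kappa\}.$$
If $\Sigma\ne\emptyset$, then $s:=10t/\kappa\le n/5$. The function $\tilde h=h\circ\Theta_s$ is positive and superharmonic on $\Omega^s$. It is harmonic on $B(z,10t)$ for each $z\in\Sigma$. By (17) and Harnack's inequality along the segment from $z$ to $\Theta_sz$, we have $\tilde h\asymp h$ on $\Sigma$.

Let $(P_v)_{v\ge0}$ be the heat semigroup killed on leaving $\Omega$. Optional stopping, (18) and Harnack's inequality give
$$\tilde h(z)-P_{t^2}\tilde h(z)\ge\mathbf E_z[\tilde h(B_\zeta);\zeta\le t^2]\ge c\,\tilde h(z)\mathbf 1_\Sigma(z).$$
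Apply $\int_0^\infty P_v\,dv$ and telescope. For $x\in\Sigma$ this gives
$$c\int_\Sigma G(x,z)\tilde h(z)\,dz\le\int_0^{t^2}P_v\tilde h(x)\,dv\le t^2\tilde h(x).$$
Thus $\int_\Sigma G(\cdot,z)h(z)\,dz\le Ct^2h$ on $\Sigma$. The left side is continuous, harmonic off $\Sigma$, and zero on $\partial\Omega$. Since $h$ is superharmonic, the inequality holds throughout $\Omega$. ∎

### 6.2 The maximum principle

Let $x,y,\rho$ be as in Theorem 1, with $\rho$ large. Put $K=\rho^{1/2}$ and $f=\tau_\Omega(\cdot,y)$, which vanishes outside $\Omega$. Split the finite set
$$X=\{z\in\Omega\cap\mathbb Z^d:|z-y|\ge K/2\}$$
into the shell $X_1=X\cap\{|z-y|\le K\}$, the boundary layer $X_2=X\cap\{\delta\le K\}$, and the bulk $X_3=X\cap\{\xi>K\}$.

**The shell.** On $X_1$, both $\Gamma(z-y)-h(z)$ and $\tau(z,y)-f(z)$ lie in $[0,C\rho^{2-d}]$. The first bound follows from the maximum principle. For the second, cut a path at its first exit from $\Lambda_{c\rho}(y)\subset\Omega$ and use (5). By (1),

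$$f=\mathsf a\,h\,\big(1+O(K^{-\epsilon_0})\big)\quad\text{on }X_1.\tag{20}$$

**The boundary layer.** By the exterior ball property, Lemma 10 applies at each $z\in X_2$, with $4K$ in place of $K$. So there is a constant $M_2\ge5$ such that

$$f(z)\le\tfrac12\max_{B(z,M_2K)}f\qquad(z\in X_2).\tag{21}$$

Let $h^+=G_{\Omega^s}(\cdot,y)$ with $s=M_3K$. By (17) and Harnack's inequality, we can fix $M_3$ so large that
$$\tfrac12h^+(z)\le h^+\le\tfrac43h^+(z)\quad\text{on }B(z,M_2K),\qquad z\in X_2.$$
Since $h^+(z)-h(z)=\mathbf E_zh^+(B_\zeta)$, estimate (18) gives a constant $\lambda$ with

$$\lambda(h^+-h)\ge h\quad\text{on }X_2.\tag{22}$$

By (19), $h\le h^+\le Ch$ on $\{\delta\ge K/2\}$, and $h^+(x)\le(1+C/K)h(x)$.

**The bulk.** Put $\eta=\gamma/(3+\gamma)$, so that $(1-\eta)(2+\gamma)=2+\eta$. For $z\in X_3$, let $r=\lfloor\xi(z)^{1-\eta}\rfloor$ and $\mathsf B_z=B(z,\xi(z)/4)$. All lattice points of $\mathsf B_z$ belong to $X$. Define
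$$\mathcal Lv(z)=\frac{2\sum_u\mu_r(u)\,\big(v(z+u)-v(z)\big)}{\sum_u\mu_r(u)\,u_1^2}.$$
The denominator is comparable to $r^2$. Theorem 4 gives

$$|\mathcal Lf(z)|\le C\xi(z)^{-2-\eta}\max_{\mathsf B_z}f.\tag{23}$$

For smooth $v$, the symmetry of $\mu_r$ and Taylor's formula give
$$|\mathcal Lv(z)-\Delta v(z)|\le C\xi(z)^{1-\eta}\sup_{\mathsf B_z}|\nabla^3v|.$$

Using a regularised distance to $\partial\Omega\cup\{y\}$, choose a smooth $\omega\ge0$ with these properties:

- $\omega=0$ where $\xi\le cK$;
- $\omega\ge\xi^{-2-\eta/2}$ where $\xi\ge K$;
- $|\nabla^j\omega|\le C\xi^{-2-\eta/2-j}$ for $j=0,1,2$.

Put $\psi=\int G(\cdot,z)\omega(z)h(z)\,dz$. Then $\Delta\psi=-\omega h$. Summing Lemma 11 over dyadic scales gives
$$0\le\psi\le CK^{-\eta/2}h.$$
Interior estimates for Poisson's equation bound the third derivatives of $h$, $h^+$ and $\psi$ on $\mathsf B_z$ by $C\xi(z)^{-3}h(z)$. Hence, on $X_3$ and for large $K$,

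$$|\mathcal Lh|+|\mathcal Lh^+|\le C\xi^{-2-\eta}h,\qquad\mathcal L\psi\le-\tfrac12\xi^{-2-\eta/2}h.\tag{24}$$

**Upper bound.** Let $\overline h=h^++\psi$, and let $z$ attain $a=\max_Xf/\overline h>0$.

If $z\in X_2$, then (21) gives $f(z)\le\frac23(1+CK^{-\eta/2})\,a\overline h(z)<f(z)$, which is impossible.

If $z\in X_3$, maximality gives $\mathcal L(f-a\overline h)(z)\le0$. But $f\le Ca\,h(z)$ on $\mathsf B_z$, so (23) and (24) give
$$\mathcal L(f-a\overline h)(z)\ge a\,h(z)\big(\tfrac12\xi(z)^{-2-\eta/2}-C\xi(z)^{-2-\eta}\big)>0.$$

Thus $z\in X_1$. By (20), $f\le\mathsf a(1+CK^{-\epsilon_0})\overline h$ on $X$.

**Lower bound.** Let $\underline h=h-\lambda(h^+-h)-\psi$ and $a'=\mathsf a(1-CK^{-\epsilon_0})$. By (20) and (22), $f\ge a'\underline h$ on $X_1\cup X_2$.

A negative minimum of $f-a'\underline h$ on $X$ would therefore occur at some $z\in X_3$, where $\mathcal L(f-a'\underline h)(z)\ge0$. However, the upper bound just proved, (23) and (24) give
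$$\mathcal L(f-a'\underline h)(z)\le h(z)\big(C\xi(z)^{-2-\eta}-\tfrac12a'\xi(z)^{-2-\eta/2}\big)<0.$$
So $f\ge a'\underline h$ on $X$.

Both $\overline h(x)$ and $\underline h(x)$ equal $h(x)(1+O(K^{-\eta/2}))$. Theorem 1 follows with $\epsilon=\min\{\epsilon_0/2,\eta/4\}$. ∎

Applying the theorem to $\Omega^{s_0}$ with $s_0=2\rho_0/\kappa$ gives, for large $n$, a bound valid up to the boundary:

$$\tau_\Omega(x,y)\le C\,G_{\Omega^{s_0}}(x,y)\qquad\text{for all distinct }x,y\in\Omega\cap\mathbb Z^d.\tag{25}$$

When $|x-y|<\rho_0$, this holds because the Green function on the right is bounded below.

## 7. Cones and cubes

### 7.1 Proof of Theorem 3

Constants may depend on $\mathcal K$ and $x$. We use two standard consequences of the boundary Harnack principle in Lipschitz domains [JK]. First, the limit defining $k_\Omega(y)$ exists, is positive and finite, and is locally uniform in $y\in\Omega$. Second,

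$$G_{\mathcal K}(z,y)\le C|z|^\alpha|y|^{2-d-\alpha}\qquad(|y|\ge2|z|).\tag{26}$$

Choose a lattice vector $v$ with $\mathcal K+B(v,\rho_0)\subset\mathcal K$. Then $\tau_{\mathcal K}(z,y)\le\tau_{\mathcal K}(z+v,y+v)$. Theorem 1, (26) and (1) give

$$\tau_{\mathcal K}(z,y)\le C\langle z-y\rangle^{2-d}\min\{1,\langle z\rangle/\langle y\rangle\}^\alpha.\tag{27}$$

The point $x$ is joined by a fixed lattice path in $\mathcal K$ to a point at distance at least $\rho_0$ from $\partial\mathcal K$. By FKG and Theorem 1, for each compact $Q\subset\mathcal K_1$ and large $n$,

$$\tau_{\mathcal K_n}(x,y)\ge c_Q\,n^{2-d-\alpha}\qquad(y\in nQ\cap\mathbb Z^d).\tag{28}$$

**An improved value of $b$.** Consider percolation in $\mathcal K$, with $W=\{x\}$, $S=\Lambda_r$ and $R=5r$. We claim that (7) holds with $\kappa=1/20$ and

$$b=Cr^{1-d-\alpha}.\tag{29}$$

Let $G^+$ be the Green function of the enlargement of $\mathcal K_{r+1}$ used in (25). Then $\tau'\le CG^+$ off the diagonal. This enlargement lies in a translate of $\mathcal K$ by a bounded vector, and also in $(-r-C,r+C)^d$.

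For $u\in\partial S$, (26) gives $G^+(x,\cdot)\le Cr^{2-d-\alpha}$ on $B(u,r/2)$. Extended by zero, this function is subharmonic on that ball. It vanishes on a half-space at bounded distance from $u$. Comparison with a harmonic function in a half-ball gives
$$G^+(x,t)\le Cr^{1-d-\alpha}\langle t-u\rangle\qquad(|t-u|\le r/8).$$
This is the first condition in (7). The second follows from (16), which gives $\sum_t\tau'(x,t)\tau'(t,u)\le Cr^2G^+(x,u)$.

**Upper bound in (a).** Cutting at the first exit from $\Lambda_r$ and using (2) and (29),
$$\mathbb P(\mathcal C_{\mathcal K}(x)\not\subset\Lambda_{2r})\le Cr^{d-1}\,b\,r^{-2}\le Cr^{-2-\alpha}.$$

**Lower bounds in (a) and (c).** Fix a closed ball $Q\subset\mathcal K_1\setminus[-\frac12,\frac12]^d$. Let $N$ count the vertices of $nQ$ joined to $x$ in $\mathcal K_n$. By (28), $\mathbb EN\ge cn^{2-\alpha}$. By the tree-graph inequality and (27),
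$$\mathbb EN^2\le C\sum_{z\in\Lambda_n}\langle z\rangle^{2-d-\alpha}\Big(n^2(\langle z\rangle/n)^\alpha\Big)^2\le Cn^{6-\alpha}.$$
Since $\mathbb P(N>0)\le Cn^{-2-\alpha}$, we have $\mathbb E[N;N\le c'n^4]\le\frac12\mathbb EN$ for small $c'>0$. Cauchy–Schwarz now gives
$$\mathbb P(N>c'n^4)\ge cn^{-2-\alpha}.$$
This proves both lower bounds.

**Upper bound in (c).** For $\nu\ge0$ and $z\in\mathcal K_n$, split the following lattice sum at $\langle y\rangle=2\langle z\rangle$ and use (27):

$$\sum_{y\in\mathcal K_n}\tau_{\mathcal K}(z,y)\,(\langle y\rangle/n)^\nu\le C_\nu\, n^2(\langle z\rangle/n)^{\min\{\alpha,\nu+1\}}.\tag{30}$$

The tree-graph inequality bounds the $k$th moment of the size of the cluster of $z$ in $\mathcal K_n$ by $C_km_k(z)$, where
$$m_1(z)=\sum_{y\in\mathcal K_n}\tau_{\mathcal K}(z,y),\qquad m_k(z)=\sum_{y\in\mathcal K_n}\tau_{\mathcal K}(z,y)\sum_{i=1}^{k-1}m_i(y)m_{k-i}(y).$$
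Induction using (30) gives
$$m_k(z)\le C_k\,n^{4k-2}(\langle z\rangle/n)^{\min\{\alpha,k\}}.$$
Take an integer $k\ge\alpha$. Markov's inequality and (a) give
$$\mathbb P(|\mathcal C_{\mathcal K}(x)|\ge n^4)\le\mathbb P(\mathcal C_{\mathcal K}(x)\not\subset\mathcal K_n)+Cn^{-4k}m_k(x)\le Cn^{-2-\alpha}.$$

**Proof of (b).** Constants may now also depend on $y$. Put
$$f_n=\frac{n^{d-2+\alpha}}{\mathsf a\,k_\Omega(y)}\,\tau_{n\Omega}(\cdot,y_n),$$
and scale the weights $\Phi_n$ of this target by the same factor. Write $\delta(z)=\operatorname{dist}(z,\partial\mathcal K)$. For each fixed $z\in\mathcal K\cap\mathbb Z^d$, (27) gives $\limsup_nf_n(z)\le C\langle z\rangle^\alpha$. If $\delta(z)\ge\rho_0$, Theorem 1 also gives

$$\limsup_n|f_n(z)-\mathfrak h(z)|\le C\delta(z)^{-\epsilon}\mathfrak h(z).\tag{31}$$

Fix a large $r$, and take $S=\Lambda_r$ and $\ell=r^{\epsilon_1/(8d)}$. Lemma 7 with (29) gives, for all large $n$,
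$$\Big|f_n(x)-\sum_{e=(u,w)}\mathbb E\big[\mathbf 1_{u\in\mathcal C}\Phi_n(e,\mathcal C_u^\ell)\big]\Big|\le C\ell^{-\beta}.$$
Here $\mathbb P(u\in\mathcal C)\le Cr^{1-d-\alpha}$ and $\Phi_n\le Cr^\alpha$.

The boundary $\partial\mathcal K$ is a closed cone of Lebesgue measure zero. So only $o(r^{d-1})$ exit edges have $\delta(u)\le d\sqrt r$, and their total contribution tends to zero as $r\to\infty$.

For the other exit edges with $u\in\mathcal K$, apply (15) with $R'=\sqrt r$, and then (31). For large $n$ this replaces $\Phi_n(e,A)$ by $\phi(e,A)\mathfrak h(u)$, with error at most $Cr^\alpha(r^{-\epsilon_1/4}+r^{-\epsilon/2})$. Define
$$U_r(x)=\sum_{e:\ u\in\mathcal K,\ \delta(u)>d\sqrt r}\mathbb E\big[\mathbf 1_{u\in\mathcal C}\,\phi(e,\mathcal C_u^\ell)\big]\,\mathfrak h(u).$$
We have shown that
$$\lim_{r\to\infty}\limsup_{n\to\infty}|f_n(x)-U_r(x)|=0.$$
The number $U_r(x)$ does not depend on $n$, $\Omega$ or $(y_n)$. Hence $f_n(x)$ and $U_r(x)$ converge to a common finite limit $U(x)$, independent of $\Omega$ and $(y_n)$. It is positive by (28). ∎

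### 7.2 Proof of Theorem 2

Take $\Omega=(-m,m)^d$ with $m=n+1$, so that $\Omega\cap\mathbb Z^d=\Lambda_n$. The Dirichlet heat kernel of the interval $(-m,m)$ satisfies the classical bound
$$p_t(a,a')\le C\min\Big\{1,\frac{(m-|a|)(m-|a'|)}t\Big\}\,t^{-1/2}e^{-(a-a')^2/(Ct)}\qquad(t>0).$$
A matching lower bound holds when $(a-a')^2\le t\le8dm^2$.

We have $G_\Omega(x,y)=\int_0^\infty\prod_ip_t(x_i,y_i)\,dt$. Integrate the upper bound over all $t$, and the lower bound over $[|x-y|^2,2|x-y|^2]$. This gives
$$G_\Omega(x,y)\asymp|x-y|^{2-d}\prod_{i=1}^d\min\Big\{1,\frac{d_i(x)d_i(y)}{|x-y|^2}\Big\}.$$
Theorem 1 therefore proves the first assertion when $\rho\ge\rho_0$.

Moving $x$ or $y$ to a nearest neighbour in $\Lambda_n$ changes both sides of that assertion by a bounded factor. For the left side this is FKG. When $n$ is large, a bounded number of such moves takes any pair to one with $\rho\ge\rho_0$. Bounded $n$ only affects the constants.

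Finally, let $\mathcal K=(0,\infty)^d$, for which $\mathfrak h(z)=z_1\cdots z_d$ and $\alpha=d$. A lattice symmetry maps $\Lambda_n$ to $\mathcal K_{2n+2}\cap\mathbb Z^d$. It takes the corner $(n,\dots,n)$ to $(1,\dots,1)$ and the centre to $(n+1,\dots,n+1)$. Theorem 3(b) gives
$$\tau_{\Lambda_n}(0,(n,\dots,n))\sim\mathsf a\,U(1,\dots,1)\,k_{\mathcal K_1}(\tfrac12,\dots,\tfrac12)\,(2n)^{2-2d}.\qquad∎$$
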